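\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcounter{paraga}[section]
\renewcommand{\theparaga}{{\bf\arabic{paraga}.}}
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\theparaga\ }}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\cN{\mathcal N}
\def\eps{\varepsilon}

\begin{document}

\title{\LARGE\textbf{A converse to Nekhoroshev's theorem: stability and instability for all analytic integrable Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the real-analytic integrable Hamiltonians for which the conclusion of Nekhoroshev's theorem holds. They are those whose directions of non-steepness stay polynomially far from rational subspaces. In particular Diophantine steepness, which Niederman proved to be sufficient, is also necessary. More generally, we attach an arithmetic function to an arbitrary analytic integrable Hamiltonian. With three or more degrees of freedom, we prove that this function determines the time of stability at every superpolynomial scale, up to the values of the exponents, and that no integrable Hamiltonian is more than exponentially stable. We also obtain the corresponding characterization in the smooth category.
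\end{abstract}

\section{Introduction and results}

\paraga Let $n\geq2$ and $\T^n=\R^n/2\pi\Z^n$, and let $B_r\subset\R^n$ be the closed Euclidean ball of radius $r$ about the origin. Fix $R,\sigma>0$. We study Hamiltonians
\[ H(\theta,I)=h(I)+f(\theta,I),\qquad (\theta,I)\in\T^n\times B_R,\qquad |f|_\sigma\leq\eps. \]
Here $f$ is real-analytic, and $|f|_\sigma$ is the supremum of its holomorphic extension to
\[ \{(\theta,I)\ :\ \max_i|\mathrm{Im}\,\theta_i|<\sigma,\ d(I,B_R)<\sigma\}. \]
The function $h$ is real-analytic, with a bounded holomorphic extension to the $2\sigma$-neighbourhood of $B_R$. It is not subject to any non-degeneracy assumption.

For $r<R$, the \emph{time of stability} $T_r(\eps,\delta)\in(0,\infty]$ is the infimum of $|t|$ over all $f$ with $|f|_\sigma\leq\eps$ and all solutions of $H$ such that $I(0)\in B_r$ and $|I(t)-I(0)|\geq\delta$.

\begin{definition}
The Hamiltonian $h$ is Nekhoroshev stable if for every $r<R$ there are $a,b>0$ such that $T_r(\eps,\eps^b)\geq\exp(\eps^{-a})$ for all small $\eps$.
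\end{definition}

The integrable Hamiltonians for which the conclusion of the KAM theorem holds are characterized by R\"ussmann's condition (see \cite{Sev03}). The same problem for Nekhoroshev's theorem is raised by Bounemoura in \cite{Bou12}. Let us recall what is known.

Nekhoroshev proved that steep Hamiltonians are stable \cite{Nek77,Nek79}; see \cite{GCB16} for improved exponents. By \cite{Ily86,Nie06}, steepness of an analytic function means that its restrictions to affine subspaces have isolated critical points. This is not a necessary condition. Generalizing examples of Guzzo, Niederman \cite{Nie07} showed that a weaker one suffices, Diophantine steepness (see also \cite{Bou11,BFN17}).

In the other direction, the restrictions of a stable Hamiltonian to \emph{rational} affine subspaces must have isolated critical points \cite{Nek79,Nie06}. This property is called rational steepness in \cite{Bou12}. When it fails, the actions can drift in a time of order $1/\eps$; see \cite{BK14} for generic perturbations when $n=2$.

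For linear Hamiltonians $h(I)=\omega\cdot I$, the gap between the two conditions was closed in \cite{Bou12}. The time of stability is computed there for every non-resonant $\omega$, and it is exponential exactly when $\omega$ is Diophantine. Our purpose is to close the gap for every analytic $h$.

\paraga Let $\Lambda$ be a non-zero linear subspace of $\R^n$, possibly $\R^n$ itself, and let $\Pi_\Lambda$ be the orthogonal projection onto it. We put $d(\Lambda,\Lambda')=\|\Pi_\Lambda-\Pi_{\Lambda'}\|$, which equals $1$ when the dimensions differ. The distance to the empty set is $1$ by convention. The subspace $\Lambda$ is \emph{rational} if it is spanned by integer vectors. Its \emph{height} is then the least $K$ such that it is spanned by integer vectors with $|k|_1=\sum|k_i|\leq K$.

A \emph{channel of direction $\Lambda$} is a non-constant continuous arc, contained in a translate of $\Lambda$, along which $\Pi_\Lambda\nabla h=0$. We do not require $\Lambda$ to be rational. Let
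\[ \cN_r(\delta)=\{\text{directions of the channels in $B_r$ of diameter at least }\delta\}. \]
Steepness says that these sets are empty, and rational steepness that they contain no rational subspace.

\begin{definition}
The Hamiltonian $h$ is Diophantine if for every $r<R$ there are $\gamma,\tau>0$ such that
\[ d(\Lambda,\cN_r(\delta))\geq\gamma(\delta/K)^\tau \]
for all $0<\delta\leq1$, all $K\geq 1$ and all rational subspaces $\Lambda$ of height $K$.
\end{definition}

The next definition is that of \cite{Nie07}, up to notation.

\begin{definition}
The Hamiltonian $h$ is Diophantine steep if for every $r<R$ there is $q$ such that the following holds for all large $x$. Every arc in $B_r$ of diameter at least $1/x$, contained in a translate of a rational subspace $\Lambda$ of height at most $x$, has a point where $|\Pi_\Lambda\nabla h|\geq x^{-q}$.
\end{definition}

Our main result is the following.

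\begin{theorem}\label{main}
For a real-analytic $h$, the following properties are equivalent:
\begin{enumerate}
\item[(i)] $h$ is Nekhoroshev stable;
\item[(ii)] $h$ is Diophantine;
\item[(iii)] $h$ is Diophantine steep.
\end{enumerate}
\end{theorem}

The implication from (iii) to (i) is Niederman's theorem. To our knowledge, its converse and the criterion (ii) are new.

\paraga Theorem~\ref{main} follows from two estimates which hold for every $h$. For $p\geq1$ and $x>1$, define
\[ \Delta_{r,p}(x)=\min\Big(\{x\}\cup\big\{\text{height of }\Lambda\ :\ \Lambda\text{ rational},\ d(\Lambda,\cN_r(1/x))\leq x^{-p}\big\}\Big). \]
If $h(I)=\omega\cdot I$ and $x$ is large, then $\cN_r(1/x)$ consists of the subspaces of $\omega^\perp$. Apart from the truncation at $x$, the number $\Delta_{r,p}(x)$ is then the least norm of an integer vector $k\neq0$ with $|k\cdot\omega|\leq x^{-p}|k||\omega|$. This is essentially the function used in \cite{Bou12}, evaluated at $x^p$.

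\begin{theorem}\label{stab}
For all $r<r'<R$ and $p\geq1$, there are $b,c>0$ such that for all small $\eps$,
\[ T_r(\eps,\eps^b)\geq\exp\Big(c\inf_{\eps^{-b}\leq x\leq\eps^{-1}}\Delta_{r',p}(x)\Big). \]
\end{theorem}

\begin{theorem}\label{instab}
Let $n\geq3$. For all $r<R$ and $0<b\leq1$, there are $p,C\geq1$ such that for every large $x$,
\[ T_r(\eps,\eps^b)\leq\eps^{-1-b}\exp\big(C\Delta_{r,p}(x)\big)\qquad\text{for some }\eps\in[x^{-p},x^{-1}]. \]
For $n=2$, the same holds for every large $x$ such that $\Delta_{r,p}(x)<x$.
\end{theorem}

Together, these estimates give a criterion for each superpolynomial time scale.

\begin{corollary}\label{scales}
Let $\phi$ be non-decreasing, with $\phi(x)/\log x\to\infty$. If $n=2$, assume also that $\phi(x)\leq x$. The following properties are equivalent:
\begin{enumerate}
\item[(i)] for every $r<R$ there are $a,b,c>0$ such that $T_r(\eps,\eps^b)\geq\exp(c\phi(\eps^{-a}))$ for all small $\eps$;
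\item[(ii)] for every $r<R$ there are $p\geq1$ and $a,c>0$ such that $\Delta_{r,p}(x)\geq c\phi(x^a)$ for all large $x$.
\end{enumerate}
\end{corollary}

Theorem~\ref{instab} combines two mechanisms. The first one turns a good rational approximation of the direction of a channel into a drifting orbit.

\begin{theorem}\label{channel}
For all $r<R$ and $0<b\leq1$, there are $\kappa,c,C>0$ with the following property. Let $\Lambda$ be rational of height $K$, and assume that $d(\Lambda,\cN_r(\delta))\leq\eta$, where $0<\eta^\kappa\leq c\delta$ and $\delta\leq1$. Then
\[ T_r(\eps,c\delta)\leq\eps^{-1-b}e^{CK}\qquad\text{for some }\eps\in[\eta,\eta^\kappa]. \]
\end{theorem}

The second one is Arnold's mechanism \cite{Arn64}. It gives a bound valid for all $h$.

\begin{theorem}\label{arnold}
Let $n\geq3$. For every real-analytic $h$ and every $r<R$, there is $\delta>0$ such that for every $a>1/2$ and all small $\eps$,
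\[ T_r(\eps,\delta)\leq\exp(\eps^{-a}). \]
\end{theorem}

Analytic perturbations with Arnold diffusion were constructed for general integrable Hamiltonians by Fontich and Mart\'{\i}n \cite{FM01}. Exponential bounds on the time were obtained for particular quasi-convex models in \cite{Bes96,Zha11}. The point of Theorem~\ref{arnold} is to bound the time with no assumption on $h$. By \cite{ZZ17}, the threshold $1/2$ cannot be lowered when $n=3$.

\paraga Here are two classes in which the criterion becomes explicit.

\begin{corollary}\label{quad}
Let $S$ be a real symmetric matrix. Then $h(I)=\frac12SI\cdot I$ is Nekhoroshev stable if and only if there are $\gamma,\tau>0$ such that
\[ |\det(Sk_i\cdot k_j)_{1\leq i,j\leq m}|\geq\gamma\big(\max_i|k_i|\big)^{-\tau} \]
for all $1\leq m\leq n$ and all linearly independent $k_1,\dots,k_m\in\Z^n$.
\end{corollary}

\begin{corollary}\label{alg}
Let $h$ be a polynomial with real algebraic coefficients. Then $h$ is Nekhoroshev stable if and only if it is rationally steep. Otherwise $T_r(\eps,\delta)\leq C/\eps$ for some $r,\delta,C>0$ and all small $\eps$.
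\end{corollary}

For such polynomials there is thus no intermediate behaviour. In the smooth category, a similar gap occurs for every $h$. Define $T_r^l$ like $T_r$, using the $C^l$ norm on $\T^n\times B_R$ instead of $|\cdot|_\sigma$.

\begin{theorem}\label{smooth}
Let $h$ be of class $C^\infty$ on $B_R$, not necessarily analytic.
\begin{enumerate}
\item[(i)] If $h$ is Diophantine steep, then for every $r<R$ there is $b>0$ with the following property: for every $N$ there is $l$ such that $T^l_r(\eps,\eps^b)\geq\eps^{-N}$ for all small $\eps$.
\item[(ii)] Otherwise there is $r<R$ such that, for all $l\geq2$ and $b>0$, we have $T^l_r(\eps,\eps^b)\leq\eps^{-1-b}$ for arbitrarily small values of $\eps$.
\end{enumerate}
\end{theorem}

Part (i) is close to the results of \cite{Bou11}. The new statement is (ii).

\paraga The main difficulty lies in Theorem~\ref{channel}. A small rotation of the actions makes a channel rational, and Nekhoroshev's construction \cite{Nek79} then produces a drift out of any vector field tangent to the channel. However, we need a vector field which is holomorphic on a fixed complex domain, is exactly tangent to the channel, and is not too small on it. The channels may be curved, they lie in singular sets, and they degenerate as the direction varies. Lemma~\ref{fields} shows that finitely many vector fields, built from the derivatives of $h$, suffice for all directions. Their size on the channel is positive but has no uniform lower bound. Lemma~\ref{move} deals with this by passing to a nearby channel.

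Section~2 contains the proofs, and Section~3 discusses the scope of the results. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend on the fixed data of each statement, but never on $\eps,\delta,\eta,x,K$ or $\Lambda$.

\section{Proof of the results}

\paraga We begin by organizing the channels into a compact family. The word \emph{definable} will mean globally subanalytic. We use the following standard facts (see \cite{BM88,DM96}).

\begin{enumerate}
\item[(D1)] Semialgebraic sets are definable, and so are restrictions of analytic functions to compact semialgebraic sets. Anything described from definable objects by a first-order formula is definable.
\item[(D2)] A definable set is a finite disjoint union of definable connected analytic submanifolds. The closure of the set of discontinuities of a definable function has smaller dimension than its domain.
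\item[(D3)] Consider a definable family of maps of one real variable, and a finite definable partition of the total graph. After removing a uniformly bounded number of points, each map is $C^1$ on each remaining interval, and its graph over this interval lies in one piece of the partition.
\item[(D4)] (\L ojasiewicz inequality.) Let $P'\subset P$ be compact and definable. If $g$ is definable, continuous and positive on $P\setminus P'$, then $g\geq c\,d(\cdot,P')^N$ on $P\setminus P'$ for some $c>0$ and $N\geq1$.
\end{enumerate}

Fix $r<R$ and $m\in\{1,\dots,n\}$. Constants will be chosen valid for all $m$. Write $u=(t,y,z)\in\R\times\R^{m-1}\times\R^{n-m}$, and for an orthogonal matrix $O$ put $F(u,O)=h(Ou)$. Consider the compact set
\[ Q=\{\pi=(O,z,t_0,t_1)\ :\ t_0\leq t_1,\ \ t_0^2+|z|^2\leq r^2,\ \ t_1^2+|z|^2\leq r^2\}. \]
The direction $\Lambda_\pi=O(\R^m\times\{0\})$ and the length $\ell(\pi)=t_1-t_0$ are Lipschitz functions of $\pi$. Set
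\[ G(\pi)=\max_{t_0\leq t\leq t_1}\ \min_{y\,:\,|u|\leq r}|\partial_{(t,y)}F(u,O)|,\qquad P=G^{-1}(0). \]
The function $G$ is continuous and definable, so $P$ is compact and definable.

Let $\Gamma\subset B_r$ be an arc of diameter at least $\delta$ in a translate of an $m$-dimensional subspace $\Lambda$. Taking the $t$-axis parallel to a longest chord of $\Gamma$, we obtain $\pi\in Q$ such that
\begin{equation}\label{arc}
\Lambda_\pi=\Lambda,\qquad\ell(\pi)=\delta,\qquad G(\pi)\leq\max_\Gamma|\Pi_\Lambda\nabla h|.
\end{equation}
In particular a channel gives a point of $P$.

For the converse, let
\[ Z=\{(u,O)\ :\ |u|\leq r,\ \partial_{(t,y)}F(u,O)=0\}. \]
Let $Z^*\subset Z$ be the set of points whose coordinate $y$ is the smallest, in the lexicographic order, among the points of $Z$ with the same $(t,z,O)$. This set is definable. For $\pi\in P$ and $t\in[t_0,t_1]$, there is by compactness a unique $y_\pi(t)$ such that $(t,y_\pi(t),z,O)\in Z^*$. By (D3), $y_\pi$ is continuous on a closed interval of length $c_0\ell(\pi)$, where $c_0>0$ does not depend on $\pi$. Hence
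\begin{equation}\label{back}
\Lambda_\pi\in\cN_r(c_0\ell(\pi))\qquad\text{for all }\pi\in P\text{ with }\ell(\pi)>0.
\end{equation}

\begin{lemma}\label{loj}
There are $c>0$ and $N\geq1$ such that every arc $\Gamma\subset B_r$ of diameter at least $\delta$, contained in a translate of a subspace $\Lambda$, satisfies
\[ \max_\Gamma|\Pi_\Lambda\nabla h|\geq c\min\big\{\delta,\ d(\Lambda,\cN_r(c_0\delta/2))\big\}^N. \]
\end{lemma}

\begin{proof}
Take $\pi$ as in \eqref{arc}. By \eqref{back}, any $\pi'\in P$ satisfies $\ell(\pi')<\delta/2$ or $\Lambda_{\pi'}\in\cN_r(c_0\delta/2)$. Thus $d(\pi,P)$ is at least a constant times the minimum in the statement. It remains to apply (D4) to $G$.
\end{proof}

We shall also use two facts of linear algebra. First, let $k_1,\dots,k_m$ be independent integer vectors of norm at most $K$, spanning $\Lambda$. Their Gram determinant is at least $1$, so the vectors of the dual basis of $\Lambda$ have norm at most $K^{n-1}$. Second, if $d(\Lambda,\Lambda')\leq1/2$, there is an orthogonal matrix $A$ with $A\Lambda=\Lambda'$ and $\|A-\mathrm{Id}\|\leq Cd(\Lambda,\Lambda')$.

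\paraga We now prove the stability estimate. The analytic ingredient is the Normal Form Lemma of P\"oschel \cite{Pos93}, which we apply around a single point.

\begin{lemma}\label{nf}
Let $0<\rho,s\leq1$ and $Ks\geq6$. Let $h$ and $f=\sum f_k(I)e^{ik\cdot\theta}$ be real-analytic, with $\|D^2h\|\leq M$ and $\sum|f_k|e^{s|k|_1}\leq\eps$ on the complex ball $|I-I_*|<4\rho$. Let $\Lambda$ be a rational subspace or $\{0\}$, and assume that
\[ \eps\leq cM\rho^2,\qquad |k\cdot\nabla h(I_*)|\geq8MK\rho\quad\text{for }k\in\Z^n\setminus\Lambda,\ |k|_1\leq K. \]
Then there is a real-analytic symplectic embedding
\[ \Phi:\{|\mathrm{Im}\,\theta_i|<s/6,\ |I-I_*|<2\rho\}\to\{|\mathrm{Im}\,\theta_i|<s,\ |I-I_*|<4\rho\}, \]
which moves the actions by at most $C\eps/(M\rho)$, such that $(h+f)\circ\Phi=h+g+f_*$. The harmonics of $g$ lie in $\Lambda$, and $|f_*|\leq\eps e^{-Ks/6}$. The constants $c,C$ are absolute.
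\end{lemma}

The action component $Y$ of $\Phi^{-1}$ is defined on the real domain $|I-I_*|\leq\rho$. Cauchy's estimates, and the fact that $\Phi$ is symplectic, give on this domain
\begin{equation}\label{Y}
|Y-I|\leq\frac{C\eps}{M\rho},\qquad |DY|\leq\frac C{s\rho},\qquad |\{\Pi_{\Lambda^\perp}Y,h+f\}|\leq\frac{C\eps}s\,e^{-Ks/6}.
\end{equation}

The geometric ingredient is a variant of the arguments of \cite{Nek77,Nie07}. Let $M\geq1$ be a bound for $\|D^2h\|$. Given $q\geq1$, define scales $\delta_0<\dots<\delta_n$ by
\[ \delta_0=\eps^{1/3},\qquad\delta_{j-1}=\delta_j^{\,q+n+1}. \]
Given $K$, let $\Lambda_j(I)$ be the span of the vectors $k\in\Z^n$ such that $|k|_1\leq K$ and $|k\cdot\nabla h(I)|\leq8MK\delta_j$.

\begin{lemma}\label{geo}
Let $r<r'<R$, let $\eps$ be small, and let $1\leq K\leq1/\delta_n$ and $T>0$. Assume the following for $0\leq j\leq n$.
\begin{enumerate}
\item[(a)] Every arc in $B_{r'}$ of diameter at least $\delta_j/2$, contained in a translate of a rational subspace $\Lambda$ of height at most $K$, has a point where $|\Pi_\Lambda\nabla h|\geq\delta_j^q$.
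\item[(b)] The action of a solution starting at $I_*\in B_{r'}$ stays within $\delta_0/4$ of $I_*+\Lambda_j(I_*)$, as long as $|t|\leq T$ and it has not left the ball $|I-I_*|\leq\delta_j$.
\end{enumerate}
Then $|I(t)-I(0)|<2\delta_n$ whenever $I(0)\in B_r$ and $|t|\leq T$.
\end{lemma}

\begin{proof}
Suppose not, and let $\Gamma$ be the path of the actions up to the first time when $|I(t)-I(0)|=2\delta_n$. We show by induction on $j$ that $\dim\Lambda_j(I_*)\geq j+1$ at every point $I_*$ of $\Gamma$. For $j=n$ this is a contradiction.

One endpoint of $\Gamma$ is at distance at least $\delta_n$ from $I_*$. Following $\Gamma$ from $I_*$ towards this endpoint, until the distance first reaches $\delta_j$, we obtain a path $\Gamma_j$. By (b), the existence of $\Gamma_0$ forces $\Lambda_0(I_*)\neq\{0\}$. This is the case $j=0$.

Let $j\geq1$, and suppose that $\Lambda=\Lambda_j(I_*)$ has dimension at most $j$. For $I\in\Gamma_j$ we have $\Lambda_{j-1}(I)\subset\Lambda$, because
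\[ 8MK\delta_{j-1}+MK\delta_j\leq8MK\delta_j. \]
By the induction hypothesis, this inclusion is an equality. Using a dual basis, we deduce that $|\Pi_\Lambda\nabla h|\leq CK^n\delta_{j-1}$ at every point of $\Gamma_j$.

Now project $\Gamma_j$ onto $I_*+\Lambda$. By (b), we obtain an arc in $B_{r'}$ of diameter at least $\delta_j/2$, along which
\[ |\Pi_\Lambda\nabla h|\leq CK^n\delta_{j-1}\leq C\delta_j^{q+1}. \]
This contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
Apply Lemma~\ref{loj} in $B_{r'}$, and put $q=pN+1$ and $b=\frac14(q+n+1)^{-n}$. Then $2\delta_n\leq\eps^b$ for small $\eps$. Let $K$ be half the infimum in the statement, so that $K\leq\eps^{-b}\leq1/\delta_n$. Let $s=\min(1,\sigma/2)$. Since $|\dot I|\leq C\eps$, the result is trivial when $Ks<6$, so we assume $Ks\geq6$.

The numbers $x_j=4/(c_0\delta_j)$ belong to $[\eps^{-b},\eps^{-1}]$. Therefore every rational subspace of height at most $K$ is at distance more than $x_j^{-p}$ from $\cN_{r'}(1/x_j)$. For an arc as in (a), Lemma~\ref{loj} gives the lower bound $c\delta_j^{pN}\geq\delta_j^q$. This proves (a).

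Next apply Lemma~\ref{nf} with $\rho=\delta_j$, with $\Lambda=\Lambda_j(I_*)$, and with $C\eps$ in place of $\eps$. This is allowed because $\rho^2\geq\eps^{2/3}$. By \eqref{Y}, the variation of $\Pi_{\Lambda^\perp}I$ during a time $T=e^{Ks/6}$ is at most $C\eps^{2/3}\leq\delta_0/4$. This proves (b), and Lemma~\ref{geo} concludes the proof.
\end{proof}

\paraga We turn to Theorem~\ref{channel}. A vector field will be called \emph{admissible} if it is real and holomorphic on the $\sigma$-neighbourhood of $B_R$, and bounded by $1$ there. The next lemma is Nekhoroshev's construction \cite{Nek79}, preceded by a rotation.

\begin{lemma}\label{drift}
Let $\gamma:[0,s]\to B_r$ be a channel of direction $\Lambda'$. Assume that it is a trajectory of an admissible vector field $X$ with values in $\Lambda'\otimes\C$. Let $\Lambda$ be rational of height at most $K$, with $d(\Lambda,\Lambda')\leq\eps\leq1/2$. Then
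\[ T_r\big(C\eps,|\gamma(s)-\gamma(0)|\big)\leq s\,\eps^{-1}e^{CK}. \]
\end{lemma}

\begin{proof}
Choose an orthogonal matrix $A$ with $A\Lambda=\Lambda'$ and $\|A-\mathrm{Id}\|\leq C\eps$. It preserves $B_r$ and the complex domain, and $\tilde h=h\circ A$ satisfies $|\tilde h-h|_\sigma\leq C\eps$. The curve $\tilde\gamma=A^{-1}\gamma$ is a channel of $\tilde h$ of direction $\Lambda$.

Take a basis $k_1,\dots,k_m\in\Z^n$ of $\Lambda$ with $|k_i|_1\leq K$, and write $A^{-1}X(AI)=\sum X_i(I)k_i$. Then $|X_i|\leq K^{n-1}$. Put
\[ f=\tilde h-h-\mu\sum_{i=1}^mX_i(I)\sin(k_i\cdot\theta),\qquad\mu=\eps K^{-n}e^{-\sigma K}, \]
so that $|f|_\sigma\leq C\eps$. Consider the curve
\[ I(t)=\tilde\gamma(\mu t),\qquad\theta(t)=\int_0^t\nabla\tilde h(I(t'))\,dt'. \]
Along it $k_i\cdot\theta(t)=0$ for all $i$. Hamilton's equations for $h+f$ therefore read $\dot\theta=\nabla\tilde h(I)$ and $\dot I=\mu\sum X_i(I)k_i$, and they are satisfied. The curve reaches $\tilde\gamma(s)$ at time $s/\mu$.
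\end{proof}

We now construct the vector fields. Cutting out smooth strata by functions from a differential algebra is a classical device (see for instance \cite{Gab96}). Here the lexicographic selection guarantees that these functions cut out curves.

\begin{lemma}\label{fields}
There are $c,C>0$ and a definable function $\lambda:P\to(0,1]$ with the following property. For every $\pi\in P$ with $\ell(\pi)>0$, some admissible vector field with values in $\Lambda_\pi\otimes\C$ has a trajectory $\gamma:[0,s]\to B_r$ which is a channel of direction $\Lambda_\pi$ and satisfies
\[ |\gamma(s)-\gamma(0)|\geq c\,\ell(\pi),\qquad s\leq C/\lambda(\pi). \]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the real algebra of functions of $(u,O)$ generated by the constants, the coordinates of $u$, and all the derivatives $\partial_u^\alpha F$. It is stable under differentiation in $u$. Each of its elements is holomorphic in $u$ and bounded on the $\sigma$-neighbourhood of $B_R$, uniformly in $O$.

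We claim that for every connected analytic submanifold $Y\subset Z^*$, there are $g_1,\dots,g_{m-1}\in\mathcal A$ which vanish on $Y$ and such that $\det(\partial g_i/\partial y_j)$ does not vanish identically on $Y$. An empty determinant is equal to $1$.

Let $\mathfrak p\subset\mathcal A$ be the ideal of functions vanishing on $Y$. Let $\nu$ be the largest integer such that the Jacobian determinant of some $g_1,\dots,g_\nu\in\mathfrak p$, with respect to some $\nu$ of the variables $y_j$, does not belong to $\mathfrak p$. Suppose that $\nu<m-1$. Choose one more variable $y_j$, and let $Lg$ be the Jacobian determinant of $(g_1,\dots,g_\nu,g)$ with respect to these $\nu+1$ variables. Then $L$ is a vector field in the $y$-directions with coefficients in $\mathcal A$, and one of these coefficients is not in $\mathfrak p$.

By maximality of $\nu$, we have $L\mathfrak p\subset\mathfrak p$. So for $g\in\mathfrak p$ all the functions $L^jg$ vanish on $Y$. By analyticity, $g$ vanishes along the local trajectories of $L$ through the points of $Y$. This applies to the components of $\partial_{(t,y)}F$. Moreover, either $|u|^2-r^2$ belongs to $\mathfrak p$, or it is negative on a dense open subset of $Y$. In both cases, the local trajectories through a dense open subset of $Y$ remain in $Z$, for times of both signs.

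These trajectories keep $(t,z,O)$ fixed. By the definition of $Z^*$, the coordinate $y_1$ has a minimum at time zero along each of them. Hence $Ly_1\in\mathfrak p$. But then $Ly_1$ vanishes along the trajectories, so $y_1$ is constant on them. Consequently $y_2$ has a minimum at time zero, and we can repeat the argument. In the end all the coefficients $Ly_j$ belong to $\mathfrak p$. This contradiction proves the claim.

Decompose $Z^*$ by (D2) and apply the claim to each piece. On each piece the determinant vanishes on a definable subset of smaller dimension, which we decompose in turn. After finitely many steps we obtain a finite definable partition $Z^*=\bigsqcup Y_i$ and tuples $g^{i}\in\mathcal A^{m-1}$ such that
\[ g^{i}=0\quad\text{and}\quad D_i:=\det\partial_yg^{i}\neq0\qquad\text{on }Y_i. \]
Define a vector field $X_i$ in the $(t,y)$-directions by $X_ig=\det\partial_{(t,y)}(g,g^{i})$. Its coefficients are in $\mathcal A$, and $X_it=D_i$. On $Y_i$ it spans the kernel of $\partial_{(t,y)}g^{i}$.

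Let $\pi\in P$ with $\ell(\pi)>0$. By (D3), there are an index $i$ and a compact interval of length $c\,\ell(\pi)$ on which $y_\pi$ is $C^1$ and has its graph in $Y_i$. On this graph $|D_i|$ has a positive minimum. Let $\lambda(\pi)$ be half the supremum of $\min(1,\min|D_i|)$ over all such indices and intervals. Put $\lambda(\pi)=1$ when $\ell(\pi)=0$. This function is positive and definable.

Choose an index and an interval with $|D_i|\geq\lambda(\pi)$. The graph of $y_\pi$ over this interval lies in $\{g^i=0\}$, so it is a trajectory of $X_i$. It is described in a time at most $2r/\lambda(\pi)$. We transport it by $O$, and we divide the finitely many $X_i$ by a common constant to make them admissible.
\end{proof}

The function $\lambda$ need not be lower semicontinuous, and its infimum may be zero. The following lemma replaces a lower bound.

\begin{lemma}\label{move}
For every $0<b\leq1$ there is $\kappa>0$ with the following property. For all small $\eta>0$ and all $\pi\in P$, there are $\eps\in[\eta,\eta^{2\kappa}]$ and $\pi'\in P$ such that
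\[ |\pi-\pi'|\leq\eps,\qquad\lambda(\pi')\geq\eps^b. \]
\end{lemma}

\begin{proof}
Put $P_0=P$, and let $P_{i+1}$ be the closure of the set of discontinuities of $\lambda|_{P_i}$. By (D2), $P_l$ is empty for some $l$. By (D4), there are $c$ and $N$ such that $\lambda\geq c\,d(\cdot,P_{i+1})^N$ on $P_i$ for every $i$.

Let $\eps_0=\eta$ and $\eps_{i+1}=\eps_i^{\,b/(2N)}$. Take the largest $i<l$ such that $d(\pi,P_i)\leq\eps_i$, and let $\pi'\in P_i$ be a nearest point to $\pi$. For small $\eta$ we have
\[ d(\pi',P_{i+1})\geq\eps_{i+1}-\eps_i\geq\eps_{i+1}/2, \]
and so $\lambda(\pi')\geq c\,\eps_i^{b/2}\geq\eps_i^b$. We take $\eps=\eps_i$ and $2\kappa=(b/(2N))^l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{channel}]
Let $\kappa$ be given by Lemma~\ref{move}. If $c$ is small, the assumption $\eta^\kappa\leq c\delta$ makes $\eta$ as small as needed. By \eqref{arc}, there is $\pi\in P$ with $\ell(\pi)=\delta$ and $d(\Lambda,\Lambda_\pi)\leq2\eta$. Lemma~\ref{move} gives $\eps'\in[\eta,\eta^{2\kappa}]$ and $\pi'\in P$ such that
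\[ \ell(\pi')\geq\delta/2,\qquad d(\Lambda,\Lambda_{\pi'})\leq C\eps',\qquad\lambda(\pi')\geq(\eps')^b. \]
Apply Lemma~\ref{fields} to $\pi'$, and then Lemma~\ref{drift}. We obtain
\[ T_r(C\eps',c\delta)\leq C(\eps')^{-1-b}e^{CK}. \]
The number $\eps=C\eps'$ belongs to $[\eta,\eta^\kappa]$. Since $K\geq1$, the constant factors can be absorbed in $e^{CK}$.
\end{proof}

Lemmas~\ref{drift} and~\ref{fields} also recover the classical fact that
\begin{equation}\label{fast}
T_r(\eps,c\delta)\leq C/\eps\quad\text{for small }\eps,\qquad\text{if }\cN_r(\delta)\text{ contains a rational subspace}.
\end{equation}
In this formula only, $C$ depends on the channel.

\paraga Next we prove Theorem~\ref{arnold}. As in \cite{Arn64}, we create a pendulum and add a much smaller coupling which vanishes on its hyperbolic tori. We then study a separatrix map (see \cite{Tre02} for such maps). For a general $h$ the Melnikov integral of a given coupling cannot be computed. We avoid this by prescribing the integral and choosing the coupling accordingly. The notation of this proof is independent of the preceding paragraphs.

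\begin{proof}[Proof of Theorem~\ref{arnold}]
\emph{Step 1: degenerate cases.} By \eqref{fast}, we may assume that no channel in $B_r$ has a rational direction. Then $h$ is not constant. Choose an open ball $U\subset B_r$ on which $\nabla h\neq0$.

Suppose that $D^2h(I)(v,v)=0$ for all $I\in U$ and all $v\perp\nabla h(I)$. The level sets of $h$ in $U$ are then locally hyperplanes. If their unit normal were not constant, some function $k\cdot\nabla h$ with $k\in\Z^n\setminus\{0\}$ would change sign in $U$, and there would be a channel of direction $\R k$. So the unit normal is a constant vector $\omega$. Every unit vector $v\perp\omega$ gives a straight channel of fixed length, which is a trajectory of the constant field $v$. By Dirichlet's principle, for large $K$ there is $k$ with $0<|k|_1\leq K$ and $|k\cdot\omega|\leq CK^{1-n}\leq CK^{-2}$. Lemma~\ref{drift}, with $K=C\eps^{-1/2}$, proves the theorem in this case.

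We may therefore assume that $v\cdot\nabla h(I_0)=0$ and $D^2h(I_0)(v,v)\neq0$ for some $I_0\in U$ and some $v$. Moving $I_0$ slightly along $v$, we can take $v=k_0\in\Z^n$, by the implicit function theorem. Replacing $H$ by $-H$ if necessary, we assume that $D^2h(I_0)(k_0,k_0)>0$. We also normalize $h(I_0)=0$.

Choose $k_1,k_2\in\Z^n$ such that $k_0,k_1,k_2$ are independent and $k_1\cdot\nabla h(I_0)\neq0$. Put
\[ q=k_0\cdot\theta,\qquad\varphi=(k_1\cdot\theta,k_2\cdot\theta),\qquad I=I_0+pk_0+J_1k_1+J_2k_2, \]
and extend $J=(J_1,J_2)$ to an affine function on $\R^n$. If $f$ depends only on $(q,\varphi,J)$, this three-dimensional space of actions is invariant, and $(q,\varphi,p,J)$ satisfy Hamilton's equations.

By the Morse lemma with parameters, near the origin we can write
\[ h=h_0(J)+s^2,\qquad p=\Phi(s,J),\qquad\partial_s\Phi>0. \]
Put $\nu=\nabla h_0$ and $E=-h_0$. We have $\nu(0)\neq0$, so $\mathcal C=\{E=0\}$ is a curve. If $\nu$ had a rational direction at every point of $\mathcal C$ near $0$, then $\mathcal C$ would be a segment of rational direction there. The curve $\{s=0,\ J\in\mathcal C\}$ would be a channel in a rational plane, which is excluded. Moving the origin along $\mathcal C$, we may thus assume that $e=\nu(0)/|\nu(0)|$ has an irrational direction.

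Let $e'$ be a unit vector orthogonal to $e$. Fix $L\in C^\infty(\T^2)$ such that
\[ L(\psi)=e'\cdot\psi-\tfrac12(e\cdot\psi)^2\qquad\text{for }|\psi|\leq2. \]

\emph{Step 2: the perturbation.} Let $V(q)=1-\cos q$. We shall take
\[ f=-\eps V(q)-\mu V(q)^{10}G(q,\varphi,J). \]
For $J$ near $0$, on the domain $\mathcal D=\{0<q<2\pi,\ E(J)>-\eps V(q)/2\}$, define
\[ s_0=\sqrt{E+\eps V},\qquad P_0=\Phi(s_0,J),\qquad S=\int_\pi^qP_0\,dq',\qquad w=\frac{V^{10}\,\partial_s\Phi(s_0,J)}{2s_0}. \]
Let $J\mapsto\bar J$ be a smooth retraction onto $\mathcal C$. Let $\chi(q)$ be smooth, with integral $1$ and support in $|q-\pi|<1$. Put
\[ G_0(q,\varphi,J)=\frac{\chi(q)}{w(q,\bar J)}\,L\big(\varphi+(\partial_JS)(q,\bar J)\big). \]
On $\mathcal C$ we have $s_0=\sqrt{\eps V}$. Hence, on the support of $\chi$, the functions $1/w(q,\bar J)$ and $\sqrt\eps\,(\partial_JS)(q,\bar J)$ are bounded with all their derivatives, uniformly in $\eps$. It follows that $|G_0|_{C^l}\leq C_l\eps^{-l/2}$ for every $l$.

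Multiply $G_0$ by a fixed cutoff equal to $1$ near $J=0$, and regard it as a periodic function of all five variables. Fix $a'\in(1/2,a)$, and let $G$ be its Fourier truncation at order $D=\eps^{-a'}$. Taking $l$ large, we find
\[ |G-G_0|_{C^3}\leq C_lD^{9-l}\eps^{-l/2}\leq\eps \]
on the real domain. The function $V^{10}G$ is entire, with $|V^{10}G|_\sigma\leq\exp(CD)$. We take $\mu=\exp(-C'D)$ with $C'$ large. Then $|f|_\sigma\leq C\eps$, which suffices since $a'<a$.

We write $O_*(\cdot)$ for a bound which holds up to a fixed power of $1/\eps$. Note that $\mu$ is smaller than every power of $\eps$.

\emph{Step 3: the return map.} On $\{H=0,\ s>0\}$ we have $\dot q=2s/\partial_s\Phi>0$, and
\[ p=P(q,\varphi,J):=\Phi\Big(\sqrt{E+\eps V+\mu V^{10}G},\,J\Big). \]
With $q$ as time, the equations are $d\varphi/dq=-\partial_JP$ and $dJ/dq=\partial_\varphi P$. In the variables $\psi=\varphi+\partial_JS$ and $J$, they keep this form, with $P$ replaced by
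\[ W(q,\psi,J)=(P-P_0)(q,\psi-\partial_JS,J). \]
On $\mathcal D$, the derivatives of order $j$ in $J$ of $P_0$ and of $S$ are $O((\eps V)^{-j})$. The factor $V^{10}$ absorbs the resulting singularities at $q=0$ and $q=2\pi$. Taylor's formula thus gives, in the $C^3$ norm with respect to $(\psi,J)$,
\[ W=\mu\,w\,G(q,\psi-\partial_JS,J)+O_*(\mu^2V)=O_*(\mu V). \]

Multiply $W$ by $\chi_0(E/(\eps V))$, where $\chi_0$ is smooth, vanishes on $(-\infty,-1/3]$ and equals $1$ on $[-1/4,\infty)$. The estimates persist, and the new Hamiltonian is defined for all small $J$. Its flow from $q=0$ to $q=2\pi$ is a map
\begin{equation}\label{kick}
(\psi^+,J^+)=(\psi,J)+\mu(-\partial_J\mathcal M,\partial_\psi\mathcal M)+O_*(\mu^2)\quad\text{in the $C^1$ norm},
\end{equation}
where
\[ \mathcal M(\psi,J)=\int_0^{2\pi}\chi_0\,w\,G(q,\psi-\partial_JS,J)\,dq,\qquad|\mathcal M|_{C^3}=O_*(1). \]
For $J\in\mathcal C$, replacing $G$ by $G_0$ in this integral gives exactly $L(\psi)$. Since $w=O(\eps^{-1/2})$, we conclude that
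\begin{equation}\label{mel}
|\mathcal M(\cdot,J)-L|_{C^2}=o(1)\quad\text{as }\eps\to0,\text{ uniformly for }|E(J)|\leq2\mu^2.
\end{equation}

Along an orbit, $E$ differs from its initial value by $O_*(\mu V(q))$ when $q\leq\pi$. It differs from its final value by $O_*(\mu V(q))$ when $q\geq\pi$. Suppose that both values are at least $\mu^2$. Then the cutoff equals $1$ along the orbit, so it is a true solution of $H$. Moreover $s^2\geq\mu^2$, so the turn takes a time at most $C/\mu$.

To start the next turn we reset $q$ from $2\pi$ to $0$. This keeps $\varphi$ and $J^+$, and replaces $\psi^+$ by
\[ \psi^{\mathrm{new}}=\psi^+-\nabla A(J^+),\qquad A(J)=\int_0^{2\pi}P_0\,dq. \]
For $\mu^2\leq E\leq2\mu^2$, differentiation under the integral gives
\begin{equation}\label{twist}
D^2A=-\beta\,\nu\otimes\nu+O(1/\mu),\qquad\beta=\int_0^{2\pi}\Big(\frac{\partial_s\Phi}{4s_0^3}-\frac{\partial_s^2\Phi}{4s_0^2}\Big)dq\asymp\frac1{\mu^2\sqrt\eps}.
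\end{equation}
Here $\asymp$ means that the ratio lies between two positive constants.

\emph{Step 4: the orbit.} Call a $C^1$ arc $(\psi(t),J(t))$, $t\in[-1,1]$, \emph{good} if
\[ |\psi(0)|\leq\tfrac1{10},\qquad|\dot\psi-e|\leq\tfrac1{10},\qquad|\dot J|\leq\mu^{3/2},\qquad\mu^2\leq E\leq2\mu^2. \]
In this step, dots denote derivatives along the arc. We claim that there is $\delta_1>0$, independent of $\eps$ and $a$, such that for small $\eps$ every good arc in $\{|J|\leq\delta_1\}$ has a subarc which the return map sends onto a good arc.

By \eqref{kick} and \eqref{mel}, along a good arc we have $\dot\psi^+=O(1)$ and
\begin{equation}\label{gain}
J^+=J+\mu\big(e'-(e\cdot\psi)e+o(1)\big),\qquad\dot J^+=\mu\big(-(e\cdot\dot\psi)e+o(1)\big).
\end{equation}
Therefore $E^+=E(J^+)$ satisfies
\[ E^+=\mu|\nu(0)|\big(e\cdot\psi+O(\delta_1)+o(1)\big),\qquad\dot E^+=\mu|\nu(0)|\big(e\cdot\dot\psi+O(\delta_1)+o(1)\big). \]
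If $\delta_1$ is small, $E^+$ increases from below $-c\mu$ to above $c\mu$, with $\dot E^+\asymp\mu$. So it goes from $\mu^2$ to $2\mu^2$ on an interval of length $\asymp\mu$. On this interval, \eqref{twist} gives
\[ \dot\psi^{\mathrm{new}}=-\beta\dot E^+\nu(J^+)+O(1),\qquad\beta\dot E^+\asymp\frac1{\mu\sqrt\eps}. \]
The curve $\psi^{\mathrm{new}}$ thus has length at least $c\eps^{-1/2}$. Reverse its orientation and parametrize it by arc length. Its velocity is then $e+O(\delta_1)+o(1)$, and the velocity of $J^+$ is $O(\mu^2)$.

Since $e$ is irrational, there is $t_*$ such that every segment of $\T^2$ of direction $e$ and length $t_*$ passes within $1/20$ of the origin. Choose $\delta_1$ small compared with $1/t_*$. Then the curve $\psi^{\mathrm{new}}$ passes within $1/10$ of the origin, at a parameter at distance more than $1$ from both ends. This proves the claim.

Start with the good arc $\psi=te$, on which $J=O(\mu^2)$ is constant with $E=\mu^2$, and apply the claim repeatedly. By \eqref{gain}, each turn increases $e'\cdot J$ by at least $\mu/2$. After at most $C/\mu$ turns, the arc contains a point with $|J|>\delta_1$. Tracing this point back, we obtain a solution whose actions start in $B_r$ and move by at least $c\delta_1$. The time needed is at most $C/\mu^2\leq\exp(C\eps^{-a'})$.
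\end{proof}

\paraga We can now deduce the remaining statements of the analytic case.

\begin{proof}[Proof of Theorem~\ref{instab}]
Take $\kappa$ from Theorem~\ref{channel}, and choose $p$ with $p\kappa b\geq2$. If $\Delta_{r,p}(x)<x$, apply that theorem with $\delta=1/x$, $\eta=x^{-p}$ and $K=\Delta_{r,p}(x)$. The resulting $\eps$ lies in $[x^{-p},x^{-1}]$ and satisfies $\eps^b\leq x^{-2}\leq c\delta$, which gives the estimate. If $\Delta_{r,p}(x)=x$ and $n\geq3$, apply Theorem~\ref{arnold} with $a=1$ and $\eps=1/x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{scales}]
Since $\phi$ is non-decreasing, Theorem~\ref{stab} shows that (ii) implies (i). Assume (i), where we may take $a,b\leq1$. For the value $\eps\leq1/x$ given by Theorem~\ref{instab},
\[ C\Delta_{r,p}(x)\geq c\phi(\eps^{-a})-2\log(1/\eps)\geq\tfrac c2\phi(\eps^{-a})\geq\tfrac c2\phi(x^a). \]
In the remaining case, where $n=2$ and $\Delta_{r,p}(x)=x$, we use $\phi(x^a)\leq x$.
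\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $h$ is Diophantine, then $\Delta_{r,p}(x)=x$ for $p=2\tau+1$ and large $x$. So $h$ is Nekhoroshev stable by Theorem~\ref{stab}.

Conversely, let $h$ be Nekhoroshev stable. Corollary~\ref{scales}, with $\phi(x)=x$, gives $p$ and $a\in(0,1)$ such that $\Delta_{r,p}(x)>x^a$ for $x\geq x_0$, where $x_0\geq1$. Given $\Lambda$ of height $K$ and $\delta\leq1$, take $x=x_0(K/\delta)^{1/a}$. Then $K<\Delta_{r,p}(x)$ and $\cN_r(\delta)\subset\cN_r(1/x)$. Hence $d(\Lambda,\cN_r(\delta))>x^{-p}$, and $h$ is Diophantine.

Lemma~\ref{loj} shows that (ii) implies (iii). Finally, suppose that $d(\Lambda,\cN_r(1/x))\leq x^{-p}$. Rotating a channel as in the proof of Lemma~\ref{drift}, we obtain an arc in $B_r$ of diameter at least $1/x$, in a translate of $\Lambda$, on which $|\Pi_\Lambda\nabla h|\leq Cx^{-p}$. So (iii) implies that $\Delta_{r,q+1}(x)=x$ for large $x$, and (ii) follows as above.
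\end{proof}

\begin{proof}[Proof of Corollary~\ref{quad}]
The difference of two points of a channel of direction $\Lambda$ lies in the kernel of the restriction to $\Lambda$ of the quadratic form. Conversely, a non-zero vector of this kernel spans a diameter of $B_r$ which is a channel. So for $\delta\leq2r$, the set $\cN_r(\delta)$ is the zero set of the function $g(\Lambda)=|\det(\Pi_\Lambda S|_\Lambda)|$.

This function is Lipschitz and definable on each Grassmannian. By (D4), it lies between $c\,d(\Lambda,\cN_r(\delta))^N$ and $Cd(\Lambda,\cN_r(\delta))$. If $\Lambda$ has an integer basis $k_1,\dots,k_m$ with norms at most $K$, then
\[ g(\Lambda)=\frac{|\det(Sk_i\cdot k_j)|}{\det(k_i\cdot k_j)},\qquad1\leq\det(k_i\cdot k_j)\leq K^{2n}. \]
The result follows from Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{alg}]
In view of \eqref{fast}, it suffices to show that a rationally steep $h$ is Diophantine. Take $r$ rational, and let $g(\Lambda,\delta)$ be the distance from $\Lambda$ to the compact set $\{\Lambda_\pi:\pi\in P,\ \ell(\pi)=\delta\}$. By \eqref{arc}, we have $g(\Lambda,\delta)\leq d(\Lambda,\cN_r(\delta))$. By \eqref{back}, we have $g(\Lambda,\delta)>0$ when $\Lambda$ is rational.

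By the Tarski--Seidenberg theorem, the graph of $g$, as a function of $(\Pi_\Lambda,\delta)$, is described by sign conditions on finitely many integer polynomials. At each point of the graph, one of them vanishes without vanishing identically in the last variable.

Let $K$ be an integer, and let $\Lambda$ have height at most $K$. The entries of $\Pi_\Lambda$ are rational, with a common denominator at most $K^{2n}$. Hence $g(\Lambda,1/K)$ is a non-zero root of a non-zero integer polynomial whose coefficients are at most $CK^C$. It is therefore at least $cK^{-C}$. Since $\cN_r(\delta)$ decreases as $\delta$ increases, $h$ is Diophantine.
\end{proof}

\paraga It remains to treat the smooth case, where cutoff functions replace Lemmas~\ref{fields} and~\ref{move}.

\begin{proof}[Proof of Theorem~\ref{smooth}]
(i) We use Lemma~\ref{geo} with $K=1/\delta_n$ and $M=1+\sup\|D^2h\|$. Diophantine steepness gives (a) for some $q$. This fixes the scales and the exponent $b$, independently of $N$.

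To check (b), replace $h$ and $f$ by their Taylor polynomials of degree $\lfloor l/2\rfloor$ in $I$ at $I_*$. Then discard the harmonics with $|k|_1>\sqrt K$. For large $l$, these operations change $H$ by at most $CK^{-l/5}$ in the $C^1$ norm on $\{|I-I_*|\leq\delta_j\}$. The new Hamiltonian satisfies the assumptions of Lemma~\ref{nf} with $\rho=\delta_j$, $s=K^{-1/2}$, $\Lambda=\Lambda_j(I_*)$, and $C\eps$ in place of $\eps$. By \eqref{Y}, along the solutions of the original Hamiltonian,
\[ \Big|\frac d{dt}\Pi_{\Lambda^\perp}Y\Big|\leq C\eps^{-1}\big(e^{-\sqrt K/6}+K^{-l/5}\big). \]
Since $K$ is a fixed positive power of $1/\eps$, this is at most $\eps^{N+1}$ when $l$ is large. So (b) holds with $T=\eps^{-N}$.

(ii) There is $r_0<R$ with the following property. For every integer $q$ there are arbitrarily small $\delta$, rational subspaces $\Lambda$ of height at most $1/\delta$, and arcs in $B_{r_0}$ of diameter at least $\delta$, in translates of $\Lambda$, on which $|\Pi_\Lambda\nabla h|\leq\delta^q$. Fix $r\in(r_0,R)$, and fix $q$ large in terms of $n,l,b$.

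After passing to a subarc, choose orthonormal affine coordinates $(t,y,z)$ in which the translate of $\Lambda$ is $\{z=0\}$, and the arc joins $0$ to $(\delta,0,0)$ inside the ball of radius $\delta$. Let $h_q$ be the Taylor polynomial of degree $q$ of $h|_{z=0}$ at $0$. The compact set
\[ \{(t,y)\ :\ |(t,y)|\leq1,\ |(\nabla h_q)(\delta t,\delta y)|\leq C\delta^q\} \]
is semialgebraic, of complexity independent of $\delta$. Its projection to the $t$-axis contains $[0,1]$.

Select the lexicographically smallest $y$ above each $t$. We can cut $[0,1]$ into a bounded number of intervals on which the components of this selection are analytic, and their derivatives up to order $2l$ are monotone. By the mean value theorem, these derivatives are uniformly bounded on the middle half of the longest interval. (This is the one-dimensional argument of \cite{Yom87}.) Scaling back, we obtain a function $y=\xi(t)$, on an interval of length $c\delta$, such that
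\[ |\xi^{(i)}|\leq C\delta^{1-i}\quad(i\leq2l),\qquad v(t):=\partial_{(t,y)}h(t,\xi(t),0)=O(\delta^q). \]
Interpolating with $|v^{(2l)}|\leq C\delta^{-2l}$, we get $|v^{(i)}|\leq C\delta^{q/2-i}$ for $i\leq l$.

Let $t_0$ be the midpoint of the interval. Let $\chi(t)$ be a cutoff supported in the interval, equal to $1$ on its middle half, with $|\chi^{(i)}|\leq C\delta^{-i}$. Put
\[ g=\chi(t)\Big(h(t,\xi(t),0)-h(t_0,\xi(t_0),0)+\partial_yh(t,\xi(t),0)\cdot(y-\xi(t))\Big). \]
Then $|g|_{C^l}\leq C\delta^{q/2-l}$. Where $\chi=1$, the graph of $\xi$ is a channel of $h-g$, and a trajectory of $X=\chi(t)(1,\xi'(t),0)$.

Write $X=\sum X_ik_i$ as in Lemma~\ref{drift}, and take
\[ f=-g-\mu\sum X_i\sin(k_i\cdot\theta),\qquad\eps=\delta^{q/3},\qquad\mu=\eps\,\delta^{n+l+1}. \]
For large $q$ and small $\delta$ we have $|f|_{C^l}\leq\eps$. The solution constructed in the proof of Lemma~\ref{drift} starts in $B_r$ and drifts by $c\delta\geq\eps^b$, in a time at most $1/\mu\leq\eps^{-1-b}$.
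\end{proof}

\section{Further comments}

\paraga Theorems~\ref{stab} and~\ref{instab} match up to constants and up to replacing $\eps$ by a power of itself. This is the precision required by Theorem~\ref{main} and Corollary~\ref{scales}. It is coarser than the precision reached for linear Hamiltonians in \cite{Bou12}, and it does not give the best exponent $a$ of a given $h$. Nor do these theorems distinguish between polynomial times. In particular, the conjecture stated in \cite{Bou12}, which concerns the time $1/\eps$, is a different question from the one answered here.

\paraga The diameter $\delta$ enters the Diophantine condition because channels can be closed curves, which may shrink to a point as their direction varies. This is why the instability in Theorem~\ref{main} is measured against $\eps^b$.

Suppose instead that one fixed set $\cN_r(\delta)$ is approximated by rational subspaces faster than every power of their height. Then Theorem~\ref{channel} gives a drift of order one in a time $\exp(\eps^{-o(1)})$, along a sequence $\eps\to0$. This is what happens for every linear Hamiltonian, and every quadratic form, which is not Nekhoroshev stable.

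\paraga As usual in Nekhoroshev theory, our notion of stability is uniform over all perturbations of a given size, and the perturbations we construct depend on $\eps$. We make no claim about a family $h+\eps f$ with $f$ fixed. Our methods also leave out exponential stability for Gevrey functions $h$ which are not analytic. Lemma~\ref{fields} is not available for them, and the cutoff functions used for Theorem~\ref{smooth} are too large in Gevrey norms.

\end{document}
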